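\documentclass[a4paper]{amsproc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem*{thA}{Theorem A}
\newtheorem*{thB}{Theorem B}
\newcommand{\Q}{\mathbf Q}\newcommand{\Z}{\mathbf Z}\newcommand{\A}{\mathbf A}
\newcommand{\V}{\mathbf V}\newcommand{\I}{\mathbb I}\newcommand{\ba}{\mathbf a}
\newcommand{\cO}{\mathcal O}\newcommand{\cB}{\mathcal B}\newcommand{\cZ}{\mathcal Z}
\newcommand{\cW}{\mathcal W}\newcommand{\cL}{\mathcal L}\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}\newcommand{\fp}{\mathfrak p}\newcommand{\fl}{\mathfrak l}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\ord}{\mathrm{ord}}\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\RG}{\mathbf R\Gamma}\newcommand{\adj}{\mathrm{adj}}\newcommand{\ad}{\mathrm{ad}^0}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

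\begin{document}
\title[The $p$-converse for Hilbert modular forms]{The $p$-converse of the Kolyvagin-Gross-Zagier theorem for Hilbert modular forms and their twists}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\pi$ be a Hilbert newform of arbitrary even weights, with trivial central character and without complex multiplication, nearly ordinary at a prime $p$. Let $\chi$ be a ring class character of a CM extension in which $p$ splits. We prove that if the Selmer group of $(\pi,\chi)$ is as small as the root number allows, then the central $L$-value or the Heegner class is non-zero. This gives a $p$-converse theorem for abelian varieties with real multiplication over totally real fields. There is no hypothesis on the residual representation or on the ramification of $p$, and both $p=2$ and exceptional zeros are allowed.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
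\tableofcontents

\section*{Introduction}

Let $F$ be a totally real field of degree $d$. Let $\pi$ be the automorphic representation of $\mathrm{PGL}_2(\A_F)$ generated by a Hilbert newform of even weights $k_\sigma\geq2$, \emph{without complex multiplication}. Fix a prime $p$ and an isomorphism $\overline\Q_p\cong\mathbf C$. Let $V$ be the $p$-adic Galois representation of $\pi$, twisted so that its determinant is the cyclotomic character $\epsilon$.

If $\pi$ has parallel weight two and occurs on a Shimura curve, $V$ is a factor of the Tate module of an abelian variety $A/F$ with real multiplication. The theorem of Kolyvagin and Gross-Zagier, as extended by \cite{YZZ}, \cite{Ne2} and \cite{FH} (the KGZ theorem), states that for $r\in\{0,1\}$
\[
\ord_{s=1/2}L(s,\pi)=r\ \Longrightarrow\ \mathrm{rank}\,A(F)=r\dim A\ \text{ and }\ \#\mathrm{Sha}(A/F)<\infty .
\]
The Selmer group $H^1_f(F,V)$ then has dimension $r$. The \emph{$p$-converse} asks to recover the order of vanishing from this dimension.

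Venerucci \cite{Ve} proved such a converse for an elliptic curve $A/\Q$ of rank one with finite $\mathrm{Sha}(A/\Q)_{p^\infty}$ and split multiplicative reduction at $p>2$. He assumes that $A[p]$ is irreducible and is ramified at a second multiplicative prime. We remove these auxiliary assumptions. We also extend the theorem to totally real base fields, abelian varieties of any dimension, ring class twists, and all even weights.

\subsection*{The main results}
Call $\pi$ \emph{nearly ordinary} at $p$ if, for each $\fp|p$, the decomposition group at $\fp$ preserves a line $V^+\subset V$ and acts on it by a character of $F_\fp^\times$ equal to $\prod_\sigma\sigma^{k_\sigma/2}$ near $1$. In weight two this holds if $A$ has potentially ordinary or potentially multiplicative reduction at each $\fp|p$.

\begin{thA}
Let $\pi$ have parallel weight two and be nearly ordinary at $p$. Assume that $d$ is odd, or that $\pi_v$ is square-integrable at some finite place $v\nmid p$. Then for $r\in\{0,1\}$
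\[
\dim H^1_f(F,V)=r\ \iff\ \ord_{s=1/2}L(s,\pi)=r .
\]
When these conditions hold, $A(F)$ has rank $r\dim A$ and $\mathrm{Sha}(A/F)$ is finite.
\end{thA}

Theorem A follows from a statement over CM fields. Let $K/F$ be a CM extension and $\chi$ a finite order character of $\A_K^\times/K^\times\A_F^\times$. Write the root number of $\pi_K\otimes\chi$ as $(-1)^r$, with $r\in\{0,1\}$. The local root numbers determine a totally definite quaternion algebra $B$ over $\A_F$ and a transfer $\pi_B$ of $\pi$.

If $r=0$, let $\cP_\chi(f)$ be the toric period of $f\in\pi_B$. If $r=1$, let $\cP_\chi(f)\in H^1(K,V\otimes\chi)$ be the Heegner class \cite[\S1.2]{Di}. This is the $(f,\chi)$-component of the Abel-Jacobi image of a CM point, equipped with the torus-invariant vector of the coefficient system. In weight two it is the Kummer class of a Heegner point.

\begin{thB}
Let $\pi$ be nearly ordinary at $p$, of any even weights, and assume that the primes of $F$ above $p$ split in $K$. If $\dim H^1_f(K,V\otimes\chi)\leq r$, then $\cP_\chi\neq0$. In particular:
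\begin{itemize}
\item[1.] if $r=0$, then $L(1/2,\pi_K\otimes\chi)\neq0$;
\item[2.] if $r=1$ and $\pi$ has parallel weight two, then $L(s,\pi_K\otimes\chi)$ has a simple zero at $s=1/2$.
\end{itemize}
\end{thB}

The converse is expected at all primes. We do not prove it at primes which are not nearly ordinary, nor for forms with complex multiplication.

\subsection*{Outline of the proof}
Let $\pi$ vary in its Hida family and $\chi$ in the anticyclotomic direction. The Selmer complex of the family is given by a square matrix $M$, and CM points give an element $\Theta$ interpolating $\cP_\chi$.

\subsubsection*{Step I: Eisenstein congruences}
For $r=0$ we prove that $\Theta^2$ divides $\det M$. The strategy is that of Skinner and Urban \cite{SU}. In particular we use their observation that a non-degenerate Fourier coefficient of a Klingen Eisenstein series on $U(2,2)$ is essentially constant in the anticyclotomic variable. We construct the series by twisting a single theta series, in the manner of \cite{BS}. We work near points of characteristic zero, so the residual representation plays no role.

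\subsubsection*{Step II: level raising in the Hida family}
For $r=1$ we reduce $\Theta$ modulo an inert prime $\fl$, following Bertolini-Darmon \cite{BD} and W.~Zhang \cite{Zh}; see also \cite{Sw}. In place of a congruence modulo $p^n$, we use the hypersurface of the family on which the level raising condition holds exactly, as in \cite{New}. These hypersurfaces accumulate at $\pi$, and Step I bounds the index of $\Theta$ along each of them.

\subsubsection*{Step III: exceptional zeros}
At a multiplicative prime both sides of these divisibilities may vanish trivially. We cancel the trivial factor along a curve where $\Theta$ can be improved, an idea of Greenberg and Stevens applied to Heegner points in \cite{Ca1}. This proves Theorem B.

\subsubsection*{Step IV: descent to $F$}
Theorem A follows by choosing $K$ with the help of \cite{FH}.

\subsection*{Recent related results}
Over $\Q$, the rank one converses of Skinner \cite{Sk} and Zhang \cite{Zh} concern good primes. Multiplicative primes are treated, under various conditions, in \cite{Ve}, \cite{SZ}, \cite{Ca2} and \cite{KY}. OpenAI \cite{OA} has announced the converse for all elliptic curves over $\Q$ at all primes; see \cite{BT}. That result contains Theorem A when $F=\Q$ and $\dim A=1$, and we do not use it. Over totally real fields the closest earlier work is Wan's extension \cite{Wan} of \cite{SU}. It requires, among other things, that $p\geq5$ be unramified in $F$ and that the residual representation be irreducible.

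\section{Hida theory}

\subsection{Notations}
Fix $K$ as in Theorem B, with quadratic character $\eta$, and write $\chi_0$ for the given ring class character. Let $\tau$ be a complex conjugation. Put $\cO_p=\cO_F\otimes\Z_p$ and $F_p=F\otimes\Q_p$. Class field theory is normalised so that $\epsilon(a)=N(a)|a|$ on $F_p^\times$. Coefficient fields are enlarged when necessary. We denote by $S$ a finite set of finite places prime to $p$, such that all fixed data are unramified outside $S$ and $p$.

Let $T$ be the torus $K^\times/F^\times$, identified with $U(1)$ by $t\mapsto t/\bar t$. Choosing a place above each $\fp|p$ identifies $T(F_p)$ with $F_p^\times$. Let $T_c^p$ be the maximal compact subgroup of $T(\A_f^p)$, and let $\Gamma\cong\Z_p^d$ be the torsion-free quotient of $T(F)\backslash T(\A_f)/T_c^p$. The map $\cO_p^\times\to\Gamma$ has finite kernel and cokernel.

Let $\cW$ be the open polydisc of characters $\chi$ for which $\chi/\chi_0$ factors through $\Gamma$. Elements of $\Gamma$ are viewed as invertible functions on $\cW$. At a place which does not split in $K$, the local component of $\chi\in\cW$ is independent of $\chi$.

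\subsection{Hida families}
Let $B\supset\A_K$ be a totally definite quaternion algebra over $\A_F$, whose number of ramified places is congruent to $r\in\{0,1\}$ modulo $2$. We identify $B_p$ with $M_2(F_p)$ so that $K_p$ is diagonal. A level $U\subset B_f^\times/\A_f^\times$ defines a finite set $X_U$ if $r=0$, and a complete Shimura curve $X_U/F$ if $r=1$.

Let $U_n\subset\mathrm{PGL}_2(\cO_p)$ consist of the matrices which are upper unipotent modulo $p^n$. For $a\in\cO_p\cap F_p^\times$ let $\ba(a)$ be the correspondence $[g]\mapsto\sum_{b\bmod a}[g\mat ab01]$. Put
\[
e=\lim\ba(p)^{n!},\qquad H=\varprojlim_n eH_r(X_{U^pU_n},\Z_p).
\]
The Hecke algebra of $H$ is generated by the $\ba(a)$ and the spherical operators outside $S$ and $p$. Its irreducible components $\I$ are the \emph{Hida families}. We use the following facts, for which see \cite{Hi1}, \cite{Fo} and \cite[\S3]{Di}.

After inverting $p$, the module $H$ is finite projective over the weight algebra $\Z_p[[\cO_p^\times]]$, and its Hecke algebra is reduced. Points of locally algebraic dominant weight are classical. At such a point the Hecke algebra is \'etale over the weights, and the fibre of $H$ is classical. Points of parallel weight two are Zariski dense in $\mathrm{Spec}\,\I$.

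Each point $x$ of characteristic zero has a Galois representation $V_x$ of determinant $\epsilon$. Call $x$ \emph{good} if the Hecke algebra is smooth at $x$, the restriction $V_x|_{G_K}$ is absolutely irreducible, and the two characters of $V_x$ at each $\fp|p$ are distinct. Near a good point the $V_x$ form a family $\V$, with exact sequences $0\to\V^+\to\V\to\V^-\to0$ at each $\fp$. The characters of $\V^+$ and $\V^-$ are $\alpha:=\ba\epsilon$ and $\ba^{-1}$. If $r=1$, then $H$ is locally a sum of copies of $\V$.

The point $x_0$ attached to $\pi$ is good. A \emph{general} point of $\I$ is a point of characteristic zero outside a proper closed subset.

\begin{lemma}\label{dist}
Let $y$ be general, let $s\in\Z_p$ be close to $0$, and let $w|p$ be a place of $K$. For $\chi$ outside a closed subset of $\cW$ of codimension at least two, the pairwise ratios of the characters $V_y^+\chi,\ V_y^-\chi,\ \epsilon^s,\ \epsilon^{1-s}$ of $G_{K_w}$ have infinite order.
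\end{lemma}
\begin{proof}
This is clear for $V_y^+/V_y^-$ and $\epsilon^{2s-1}$. Each of the other conditions fails only when $\log\chi_w$ is a prescribed homomorphism. Let $\varpi$ generate a power of $w$, and put $t=\varpi/\bar\varpi$.

If $d>1$, the image of $K_w^\times$ in $\Gamma$ has rank at least two. Indeed, either $K_w\neq\Q_p$, or $t$ is a unit of infinite order at another prime above $p$.

If $d=1$, then $\log\chi_w(t)=0$. At a classical point of weight greater than two, the values at $t$ of $V_y^\pm$ are $p$-adic units of complex absolute value $|t|_w^{1/2}\neq1$. So their logarithms are non-zero for general $y$, and this persists after twisting by $\epsilon^{\pm s}$.
\end{proof}

\begin{lemma}\label{div}
Let $\cZ\ni z_0$ and $\cB$ be closed polydiscs, and let $P,Q\in\cO(\cZ\times\cB)$ with $P(z_0,\cdot)\neq0$. Suppose that $P(z,\cdot)$ divides $Q(z,\cdot)$ for a set of $z$ which is Zariski dense in every polydisc around $z_0$. Then $P$ divides $Q$ after shrinking $\cZ$.
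\end{lemma}
\begin{proof}
After an automorphism of $\cB$, and after shrinking $\cZ$, the function $P$ is distinguished in the last variable. The Weierstrass remainder of $Q$ vanishes on a dense set of fibres, so it is zero.
\end{proof}

\subsection{Selmer complexes}\label{selc}
Let $x$ be good, and let $\cB\subset\cW$ be a closed polydisc around $\chi_0$ such that
\begin{equation}\label{acyc}
\RG(K_w,V_x\otimes\chi)=0\quad\text{for all $\chi\in\cB$ and all $w$ above split places of $S$.}
\end{equation}
This persists on a small polydisc $\cZ$ around $x$, and after twisting by $\epsilon^s$ with $s$ close to $0$. By purity, $\RG(K_w,V_x\otimes\chi_0)=0$ for all $w\nmid p$ when $x$ is classical. In that case \eqref{acyc} holds for small $\cB$.

Let $C$ be the Selmer complex \cite{Ne1} of $\V\otimes\chi$ over $\cZ\times\cB$, with local conditions $\RG(K_w,\V^+\otimes\chi)$ at $w|p$ and zero at $S$. In Section \ref{raise} we use, at one inert place, another perfect local condition which is generically acyclic on $\cZ$. In either case the irreducibility of $V_x$ and the Euler characteristic formula show that $C$ is represented by a square matrix $M$, placed in degrees $1$ and $2$. Put $\Delta=\det M$.

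\section{Theta elements and Heegner classes}

\subsection{The element $\Theta$}
An \emph{eigenform} is a Hecke-linear map $\varphi:H\to\I$ if $r=0$, and a Hecke- and Galois-linear map $\varphi:H\to\V$ if $r=1$. For a point $z$ of the tower put $\phi(z)=\varphi(e[z])$. If $r=1$, then $e[z]$ has degree zero on every component and we replace it by its Kummer class. Thus $\phi(z)\in H^1(F',\V)$ when $z$ is defined over $F'$.

We call $\varphi$ \emph{adapted} if it satisfies three conditions. It is spherical outside $S$ and $p$. It transforms under $T_c^p$ by $\chi_0^{-1}$. At each split $v\in S$ it is fixed by the twisting idempotent which projects Kirillov models onto the line of $\chi_{0}^{-1}1_{\cO_v^\times}$.

Put $b_n=\mat{p^n}101$ and $\mathcal G_n=T(F)\backslash T(\A_f)/T_c^p(1+p^n\cO_p)$. At level $U_j$ with $j\leq n$, the trace of the CM point $[b_{n+1}]$ is $\ba(p)[b_n]$. Hence for adapted $\varphi$ we may define
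\begin{equation}\label{theta}
\Theta(x,\chi)=\lim_n\ \ba_x(p)^{-n}\sum_{t\in\mathcal G_n}\chi(t)\,\phi_x(tb_n).
\end{equation}
For $r=0$ this is an element of $\I[[\Gamma]]$. For $r=1$ the sum is read as a corestriction, and $\Theta\in H^1(K,\V\otimes\chi)$ is the big Heegner class of \cite{Ho}, \cite{Fo}. In that case \eqref{theta} holds literally after restriction to $K^{\rm ab}$.

Let $x$ be classical, let $f$ be the vector given by $\varphi_x$, and let $\chi$ have finite order. The map $\varphi_x$ uses the highest weight vector $v$ of the coefficient system, while $\cP_\chi$ uses the $T$-invariant vector $v_0$. Suitable multiples of $b_n^{-1}v_0$ tend to $v$. So, as in \cite{Di}, there are non-zero constants $c_n$ with
\begin{equation}\label{spec}
\Theta(x,\chi)=\lim_n c_n\,\cP_\chi(b_nf).
\end{equation}
The Kirillov function of $f$ at $p$ is $\alpha_0|\cdot|^{1/2}1_{\cO_p}$, where $\alpha_0|\cdot|^{1/2}$ is the smooth part of $\alpha_x$. The local toric integral of $c_nb_nf$ at $p$ is therefore a fixed non-zero multiple of
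\begin{equation}\label{gauss}
\int_{p^{-n}\cO_p}\alpha_0\chi(a)\psi(a)\,d^\times a\ \doteq\ \gamma(1/2,\alpha_0\chi_p)^{-1}\qquad(n\gg0).
\end{equation}
Here $\psi$ is the additive character and $\doteq$ denotes equality up to a non-zero constant.

\subsection{Non-vanishing}
Since $\pi$ has no CM, the Lie algebra of the image of $G_F$ is reductive, and its semisimple part $\mathfrak s$ acts absolutely irreducibly on $V$ and on $\ad V$.

\begin{lemma}\label{gal}
Let $F'/F$ be metabelian and let $\Omega$ be the kernel of $G_{F'}$ on $V$. Restriction to $\Omega$ is injective on $H^1(F',V)$ and on $H^1(F,\ad V)$. If $\kappa\in H^1(F',V)$ is non-zero, then $\omega\mapsto\kappa((\omega\tau)^2)$ is a non-zero homomorphism on $\Omega$.
\end{lemma}
\begin{proof}
The Lie algebra of the image of $G_{F'}$ contains $\mathfrak s$. The first claim follows because $H^0$ and $H^1$ of $\mathfrak s$ vanish on $V$ and $\ad V$.

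Put $\kappa'(\omega)=\tau\kappa(\tau\omega\tau)$, so that $\kappa((\omega\tau)^2)=\kappa(\omega)+\tau\kappa'(\omega)$. The image of $(\kappa,\kappa')$ spans a non-zero $\mathfrak s$-submodule of $V^2$. It is not contained in $\{v+\tau v'=0\}$, because $\tau$ is not scalar.
\end{proof}

\begin{prop}\label{nonvan}
If $\varphi$ is adapted and $\varphi_{x_0}\neq0$, then $\Theta(x_0,\cdot)\neq0$.
\end{prop}
\begin{proof}
We adapt the argument of Cornut and Vatsal. Fix $\fp|p$, and a finite order $\chi_1\in\cW$ which is very ramified at all primes above $p$. In \eqref{theta}, sum only over the units at the primes other than $\fp$. This replaces $\varphi_{x_0}$ by a map $\varphi^\flat$ on the full $p$-tower, which is non-zero by \eqref{spec} and \eqref{gauss} applied at those primes.

The map $\varphi^\flat$ is ordinary at $\fp$, and transforms by $\chi_1^{-1}$ under the maximal compact subgroup $T_c^\fp$ of $T(\A_f^\fp)$. Let $R$ be a set of representatives for the torsion of $T(F)\backslash T(\A_f)/T_c^\fp$. It suffices to find $N$ such that, for all large $n$, there is a $t\in T(\A_f)$ with
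\begin{equation}\label{goal}
\sum_{\delta\in R}\chi_1(\delta)\,\phi^\flat(t\delta b_{n,\fp})\not\equiv0\pmod{p^N}.
\end{equation}

\emph{Reduction to a function on a finite set.} We first produce a function $\bar\phi$ modulo $p^N$, on the finite set of a definite algebra, which is non-zero on the half $X^+$ where $\eta\circ\mathrm{nr}=1$. If $r=0$ we reduce $\phi^\flat$, using that $\pi\not\cong\pi\otimes\eta$.

Let $r=1$, and let $V^\circ$ be the lattice spanned by the image of $\varphi^\flat$. The second derived group of $G_F$ has no invariants on $V$. Hence a fixed power $p^c$ kills $H^0(F',V/V^\circ)$ for all metabelian $F'/F$. Modulo $p^N$, the classes $\phi^\flat(z)$ are the fibres of a $V^\circ/p^N$-torsor over some $X_U$. Its geometric monodromy has exponent $p^N$ on some component.

Reduce at a place of good reduction. By Chebotarev's theorem there is an ordinary point, over a finite field trivialising $V^\circ/p^N$, whose Frobenius has order $p^N$. Its canonical lift \cite{Car} is a point $z$ with CM by some field $K'$. Lift $z$ to the tower and put $F'=K^{\rm ab}K'^{\rm ab}$. Restriction to $F'$ loses at most $p^c$, and $p^c$ kills the torsion of $H^1(F',V^\circ)$. So for $N>2c$ the class $\phi^\flat(z)\in H^1(F',V)$ is non-zero.

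By Lemma \ref{gal} it is non-zero on some $(\omega\tau)^2$. Enlarge $N$ so that this value is non-zero modulo $p^N$, and choose a prime $\fl$ with Frobenius close to $\omega\tau$. Then $\fl$ is inert in $K$ and $K'$. The supersingular points modulo $\fl$ are rational over the quadratic extension of the residue field, and form the finite set of a definite algebra \cite{Car}, \cite[\S3]{CV}.

Let $\bar\phi$ send a supersingular point to its Frobenius in the torsor. It is non-zero at the reduction of $z$. It is non-zero on $X^+$, because $\Fr_\fl$ interchanges the two halves. Localising at $\fl$, it suffices to prove \eqref{goal} for $\bar\phi$.

\emph{Equidistribution.} Suppose that $\bar\phi|_{X^+}$ factored through the reduced norm. Then $\ba(\varpi_\fp)$ would act on it as $N\fp$ times a translation, hence nilpotently, contrary to ordinarity. So $\bar\phi$ is non-constant on some fibre of the norm in $X^+$.

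The elements of $R$ are distinct modulo $T(F)T(\A_f^\fp)$. Indeed, if $u\in T(\A_f^\fp)$ has a power in $T(F)T_c^\fp$, the global factor is trivial at $\fp$, and so $u\in T_c^\fp$. Under this condition \cite[Corollary 2.10]{CV} states that for large $n$ the set of tuples $([t\delta b_{n,\fp}])_{\delta\in R}$ is a union of products of fibres of the norm. Moving one coordinate within the fibre just found changes the sum in \eqref{goal}.
\end{proof}

\subsection{An auxiliary CM form}
\begin{lemma}\label{cm}
There is a nearly ordinary form $\pi'$ of parallel weight two, with CM by $K$, which has an eigenform $\phi'$ on a definite algebra $B'$, adapted to $\chi_0^{-1}$, whose element \eqref{theta} satisfies $\Theta'(\chi_0^{-1})\neq0$.
\end{lemma}
\begin{proof}
Let $\pi_{\chi_0}$ be the automorphic induction of $\chi_0$, which has weight one. Embed $K$ in $M_2(F)$ so that the fixed point in the upper half space has a $p$-ordinary CM type. By real approximation, some holomorphic form in $\pi_{\chi_0}$ does not vanish at this point. It then has a non-zero toric period against some character $\xi$. This character satisfies $\xi|_{\A_F^\times}=\eta$ and has infinity type $z/|z|$ for an ordinary CM type.

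By the formula of Waldspurger \cite{Wa1}, or of Hecke if $\pi_{\chi_0}$ is Eisenstein, $L(1/2,\pi_{\chi_0}\times\pi_\xi)\neq0$. Put $\pi'=\pi_\xi$. By \cite{Wa1} again, a transfer of $\pi'$ to a definite algebra has a non-zero $\chi_0^{-1}$-period. Adapted vectors are test vectors away from $p$. At $p$, the integral \eqref{gauss} is non-zero because $\alpha_0$ is unitary.
\end{proof}

From now on $S$ contains the bad places of $\pi'$ outside $p$, and $\cB$ is so small that $\Theta'(\chi^{-1})\neq0$ for all $\chi\in\cB$. This condition depends only on $K$ and $\chi_0$.

\section{The Rankin-Selberg $p$-adic $L$-function}\label{rs}

In this section and the next, $r=0$ and $x$ is a good point of a Hida family $\I$ satisfying \eqref{acyc}. We fix an adapted eigenform with $\Theta(x,\cdot)\neq0$.

\subsection{Hida's functionals}
Let $G_n=U(n,n)$, with Siegel Levi subgroup $\GL_n(K)$. Consider holomorphic forms $\mathcal F$ of even scalar weight $m$ and fixed tame level, invariant under the integral Siegel unipotents at $p$. Write $c_{\mathcal F}(\beta,g)$ for the Fourier coefficient at a $p$-integral Hermitian matrix $\beta\geq0$ and at $g\in G_n(\A_f^p)\times\GL_n(K_p)$, multiplied by $N_{K/\Q}(\det g_p)^{m/2}$.

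Let $\mathcal V_n$ be the completion of this space for the supremum of the coefficients with $g_p\in\GL_n(\cO_{K,p})$. For $a\in\cO_p\cap F_p^\times$ define $U_a$ by $c_{U_a\mathcal F}(\beta,g)=c_{\mathcal F}(\beta,ga)$. Forms on $G_1$ with trivial central character are the same as forms on $\mathrm{PGL}_2$ supported where $\eta\circ\det=1$. The Levi element $t$ corresponds to $\mat{t\bar t}001$.

A \emph{functional} $\ell$ is a Hecke-linear map to $\I$ from Hida's module of ordinary families of Hilbert cusp forms of some tame level \cite{Hi1}, \cite{Hi2}. We extend it to all tame levels by averaging. At a general or classical point $y$ it gives a continuous linear form $\ell_y$ on $p$-adic cusp forms of weight $\alpha_y|_{\cO_p^\times}$, on which $\mat a001$ acts by $\alpha_y(a)$. At a classical point, $\ell_y$ pairs the ordinary projection with a vector $f\in\pi_y^p$, and every $f$ arises up to a scalar.

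Let $W_1,W_2$ be the Whittaker functions away from $p$ of two holomorphic forms of parallel weights with inverse central characters. If the weights are odd, twist them by $|\det|^{-1/2}$ and $|\det|^{1/2}$. The coefficients
\[
\sum_{n_1+n_2=n}\alpha(n_1)\,W_1\big(\mat{n_1}001g\big)\,W_2\big(\mat{n_2}001g\big),
\]
with $n_1,n_2$ totally positive and prime to $p$, define a family of $p$-adic cusp forms of weight $\alpha$. Let $\ell(W_1,W_2)$ be its image under $\ell$.

Only coefficients with $n$ arbitrarily divisible by $p$ affect $\ell$. Consequently, take any product of weight $\alpha$ of $p$-adic twists of the two forms by characters, the first supported on indices prime to $p$. Its image under $\ell$ is a constant multiple of $\ell(W_1,W_2)$.

\begin{lemma}[cf.\ \cite{Hi2}]\label{unfold}
Let $y$ be classical of parallel weight $k$. Let $W_1$ belong to $\sigma_1$, and let $W_2$ come from a Godement section of an Eisenstein representation $\sigma_2=\mathrm{Ind}(\mu,\mu')$. Suppose that the two weights add up to $k$. Then
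\[
\ell_y(W_1,W_2)=c\cdot\gamma(1/2,\sigma_{1,p}\otimes\alpha_0\mu_p)^{-1}\prod_{v\nmid p\infty}Z_v(f,W_1,W_2).
\]
Here $Z_v$ is the local Rankin-Selberg integral, equal to $L(1/2,\pi_{y,v}\times\sigma_{1,v}\otimes\mu_v)$ for unramified data. The constant $c\neq0$ depends on $\sigma_1$ only through its weight and central character.
\end{lemma}
\begin{proof}
Unfolding \cite{Ja} factors the projection $\sigma_1\otimes\sigma_2\to\pi_y$ into local trilinear forms, in which $\sigma_2$ is viewed as an induced representation. At $p$ we may instead view $\pi_{y,p}$ as induced from $\alpha_0$. On expanding the Jacquet integrals, the two trilinear forms become the two sides of the local functional equation of $\sigma_{1,p}\otimes\alpha_0\mu_p$. They therefore differ by its gamma factor.

In the second realisation the ordinary projection is evaluation at the identity. It is the integral of the product of the two Kirillov functions against $\alpha_0^{-1}|\cdot|^{-1/2}$. The integrand is constant on $\cO_p^\times$ and zero elsewhere.
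\end{proof}

\subsection{Divisibilities}
Let $\lambda$ run over the disc of characters of the cyclotomic $\Z_p$-extension of $F$. Let $W_\chi$ be a family of Whittaker functions of $\pi_\chi$ given by Schwartz functions. Let $W_\lambda$ be a family for $\mathrm{Ind}(\lambda,\eta\lambda^{-1})$ given by Godement sections. Then $\ell_y(W_\chi,W_\lambda)$ is a bounded analytic function of $(y,\lambda,\chi)$.

\begin{prop}\label{Lp}
There is one such function $\cL$ with the following properties, for $y$ general and close to $x$.
\begin{itemize}
\item[1.] $\cL(y,1,\cdot)$ is non-zero, and is divisible by $\Theta(y,\cdot)^2$ in $\cO(\cB)$.
\item[2.] For $\lambda$ close to $1$, $\cL(y,\lambda,\cdot)$ divides every $\ell_y(W_\chi,W_\lambda)$ in $\cO(\cB)$.
\end{itemize}
\end{prop}
\begin{proof}
At a split $v\in S$, take for $W_\chi$ a fixed Kirillov function supported near $1$, and take a Godement section supported very near $(0,1)$. Then $Z_v$ is independent of $\chi$. At non-split places this holds for any data. Outside $S$ use unramified data.

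Let $y$ have parallel weight two, and let $\lambda,\chi$ have finite order, with $\chi$ very ramified at $p$. By Lemma \ref{unfold}
\begin{equation}\label{interp}
\cL(y,\lambda,\chi)=\frac{c(y,\lambda)\,L^{Sp}(1/2,\pi_{y,K}\otimes\chi\lambda)}{\gamma(1/2,\alpha_0\lambda_p\chi_p)\,\gamma(1/2,\alpha_0\lambda_p\chi_p^{-1})}.
\end{equation}
Let $j$ be a rational element of the quaternion algebra inducing conjugation on $K$. Apply Waldspurger's formula to $\cP_\chi(b_nf)^2=\cP_\chi(b_nf)\cP_{\chi^{-1}}(jb_nf)$. Using \eqref{gauss} and the local functional equations, we get
\[
\Theta(y,\chi)^2=c'(y)\chi(t)\prod_{v\in S\text{ split}}\gamma(1/2,\pi_{y,v}\otimes\chi_v)\cdot\frac{L^{Sp}(1/2,\pi_{y,K}\otimes\chi)}{\gamma(1/2,\alpha_0\chi_p)\,\gamma(1/2,\alpha_0\chi_p^{-1})}
\]
for a fixed $t\in T(\A_f)$. Choose such a $y$ with $\Theta(y,\cdot)\neq0$. Then choose $\ell$ and the remaining data so that $c(y,1)\neq0$. It follows that $\cL(y,1,\cdot)\neq0$ for general $y$.

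Let $\mathrm{Eul}(y,\lambda,\chi)$ be the product of the Euler polynomials of $\V\otimes\chi\lambda$ above the split places of $S$. By \eqref{acyc} it is invertible on $\cB$ for $(y,\lambda)$ close to $(x,1)$. For arbitrary data, $Z_v$ divided by the local $L$-factor is a Laurent polynomial in $\chi(\varpi_v)$ \cite{Ja}. Its degree is bounded in terms of the level, by the support of Whittaker functions and the functional equation.

Let $(P,Q)$ be $(\Theta^2,\cL|_{\lambda=1})$ or $(\cL,\ell(W_\chi,W_\lambda))$. The formulae above give a finite set $I\subset\Gamma$ such that the functions $\mathrm{Eul}\cdot Q$ and $\gamma P$ ($\gamma\in I$) of $\chi$ are linearly dependent at a Zariski dense set of parameters. Linear dependence is a closed condition, so it holds at all parameters. The $\gamma P$ are independent whenever $P\neq0$. At such parameters $P$ divides $\mathrm{Eul}\cdot Q$.
\end{proof}

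\begin{lemma}\label{inj}
Let $\mathcal U\subset\pi'^{p}$ be a finite-dimensional space of vectors which are spherical outside $S$. There are finitely many functionals $\ell_i$ and Godement families $E_{i,\lambda}$ in $\mathrm{Ind}(\lambda|\cdot|^{-1/2},\lambda^{-1}|\cdot|^{1/2})$, spherical outside $S$, with the following property. For general $y$ and $\lambda\neq1$ close to $1$, the map $W'\mapsto(\ell_{i,y}(W',E_{i,\lambda}))_i$ is injective on $\mathcal U$.
\end{lemma}
\begin{proof}
It suffices to find one pair $(y,\lambda)$ at which the map is injective. Take $y$ of parallel weight $k\geq6$, and let $\lambda$ be $\epsilon^{k/2-1}$ times a very ramified finite order character. The Euler product in Lemma \ref{unfold} converges absolutely, and the gamma factor is finite and non-zero. The trilinear form at $S$ is non-zero and invariant, so it has no kernel in the irreducible representation $\pi'_S$.
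\end{proof}

\section{A divisibility of Skinner-Urban type}

We keep the assumptions of Section \ref{rs}. This section is devoted to the following theorem.

\begin{theo}\label{defin}
After shrinking $\cZ$, the function $\Theta^2$ divides $\Delta$ in $\cO(\cZ\times\cB)$.
\end{theo}

Fix a general $y\in\cZ$. Fix a large integer $s$, divisible by $2(p-1)$ and $p$-adically close to $0$, and put $m=2s+2$. Write $\cL_s=\cL(y,\epsilon^s,\cdot)$, and let $\Delta_s\in\cO(\cB)$ be the determinant of the Selmer complex of $V_y(-s)\otimes\chi$. We shall prove that
\begin{equation}\label{main}
\cL_s\ \text{divides}\ \Delta_s\ \text{in}\ \cO(\cB).
\end{equation}
This implies the theorem. Indeed, Lemma \ref{div} in the variable $s$ and Proposition \ref{Lp} show that $\Theta(y,\cdot)^2$ divides $\Delta(y,\cdot)$. We then apply Lemma \ref{div} in the variable $y$.

\subsection{The Eisenstein family}
Let $Y=B'\oplus K^{m-2}$, a definite Hermitian space of dimension $m$ with a self-dual lattice outside $S$. Let $\Phi'$ and $\Phi''$ be Schwartz functions of $\mathbf x\in Y_f^2$ and $z\in Y_f$, standard outside $S$. Let $\Psi$ be a locally constant function on $\cO_{K,p}^2$.

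Form the theta series of $\Phi'(\mathbf x)\Phi''(z)\Psi(b)$, where $b=(\mathbf x,z)$ is the vector of inner products, and average it over $U(Y)(F)\backslash U(Y)(\A)$. This is a form $\mathcal E_\Psi$ on $G_2\times G_1$. Its coefficients are
\[
\sum_b\Psi(b)\,c\mat{\beta}{b}{b^*}{n},
\]
where $c$ denotes the coefficients of one fixed form on $G_3$. Since these are bounded, $\mathcal E_\Psi\in\mathcal V_2\widehat\otimes\mathcal V_1$ is defined for every continuous $\Psi$.

Now take $\Psi$ supported on primitive vectors, with values in the bounded functions of $\chi\in\cW$, and such that
\[
\Psi(bt)=\chi(t)^{-1}\nu(t\bar t)\Psi(b)\quad(t\in\cO_{K,p}^\times),\qquad\nu:=\alpha_yN^{-m/2}.
\]
Multiply $\mathcal E_\Psi$ by $\chi\circ\det$ on $G_1$ and average over the centre of $G_1$. The result has weight $\alpha_y$ in the second variable. It has no constant term in that variable, since $b\neq0$. Applying a functional $\ell_y$, spherical outside $S$, gives a family $\cK$ of elements of $\mathcal V_2$ over $\cW$.

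We normalise Galois parameters $\rho$ for $G_2$ so that $\rho^\tau\cong\rho^\vee(1)$.

\begin{lemma}\label{hecke}
At split places outside $S$ and $p$, the family $\cK$ has the Hecke eigenvalues of $V_y\otimes\chi\oplus\epsilon^s\oplus\epsilon^{1-s}$.
\end{lemma}
\begin{proof}
The spherical theta correspondence from $\GL_{2n}$ to $\GL_m$ adjoins to the Satake parameters those of the trivial representation of $\GL_{m-2n}$. A Hecke operator of $\GL_4$ can thus be moved to $\GL_m$ and then, because of the averaging, to $\GL_2$. The effect is to adjoin $q^{\pm(m-3)/2}$ to the parameters of $\GL_2$, and $(m-3)/2=s-1/2$. A change of conventions inverts $\chi$. This is harmless, as $\tau$ identifies the Selmer complexes for $\chi$ and $\chi^{-1}$.
\end{proof}

\subsection{Fourier coefficients}
Let $\mathbf x\in Y^2$ have Gram matrix $\beta$. Let $Y_1$ be its span and $Y_2=Y_1^\perp$. Witt's theorem unfolds the $\beta$-coefficient of $\mathcal E_\Psi$ at $g$ as
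\begin{equation}\label{FJ}
\int_{U(Y_2)(\A_f)\backslash U(Y)(\A_f)}(g\Phi')(h^{-1}\mathbf x)\,\vartheta_h\,dh.
\end{equation}
Here $\vartheta_h$ is the theta series on $G_1$ of $\Phi''(h^{-1}z)\Psi((\mathbf xg_p,z))$, averaged over $U(Y_2)$.

Suppose that $\mathbf xg_p$ spans a self-dual lattice in $Y_{1,p}$. Then $h_p$ runs over a single coset of the stabiliser of the lattice of $Y_p$, and the Schwartz function at $p$ is a product on $Y_1\oplus Y_2$. By the Siegel-Weil formula, \eqref{FJ} is then a finite sum of products of a theta series of $Y_1$ and an Eisenstein series of weight $\dim Y_2$, the latter spherical at $p$.

Let $\beta_0$ be the Gram matrix of a basis of $B'$ spanning $M_2(\cO_p)$ at $p$. This basis identifies $\cO_{K,p}^2$ with $M_2(\cO_p)$.

\begin{prop}\label{coef}
\begin{itemize}
\item[1.] The coefficients $c_\cK(\beta,g)$ with $\det\beta=0$ are divisible by $\cL_s$ in $\cO(\cB)$.
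\item[2.] Suppose that $\Psi$ is supported on $\GL_2(\cO_p)$ and $g_p=1$. Then
\[
c_{U_a\cK}(\beta_0,g)=\alpha_y(a)^2\epsilon(a)^m\Big(\sum_{\mathfrak d|a^2}N\mathfrak d^{\,m-3}\Big)c_\cK(\beta_0,g).
\]
\item[3.] For each $\chi\in\cB$ there are data as in 2 such that $c_\cK(\beta_0,g)$ is non-zero at $\chi$.
\end{itemize}
\end{prop}
\begin{proof}
The functional $\ell_y$ only sees vectors $z$ with $(z,z)\in p\cO_p$. For such $z$ we compare translation by a scalar $a\in\cO_{K,p}\cap K_p^\times$ on $G_2$ with translation by $\bar a$ on $G_1$. The argument of $\Psi$ is the same in both cases. Apart from the normalising characters, the two coefficients differ by a ratio of volumes. These are the volumes of the sets of $h_p$ making the lattices $\langle\mathbf xa,z\rangle$ and $\langle\mathbf x,z\bar a\rangle$ integral.

1. The coefficient at $\beta=0$ vanishes. In rank one, weak approximation and a linear change of $\Psi$ reduce us to $\mathbf x=(x_1,0)$, with $(x_1,x_1)$ a unit at $p$ and $g_p=a$ as above. Since $b$ is primitive, both lattices are self-dual, so the volumes agree. Translation by $\bar a$ on $G_1$ multiplies the value of $\ell_y$ by a unit. We may therefore take $a=1$.

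Now \eqref{FJ} is a sum of products of a theta series of rank one, supported on indices prime to $p$, and an Eisenstein series of weight $2s+1$. The twist and the average over the centre put the two factors in $\pi_\chi$ and $\mathrm{Ind}(|\cdot|^s,\eta|\cdot|^{-s})$. So the coefficient is a combination of functions $\ell_y(W_\chi,W_{\epsilon^s})$, and Proposition \ref{Lp} applies.

2. The lattice $\langle\mathbf x,za\rangle$ is self-dual. The lattice $\langle\mathbf xa,z\rangle$ is the orthogonal sum of a self-dual plane and a vector whose norm is $a^2$ times a unit. Splitting off the plane, the ratio of volumes is the quotient of the coefficients at $a^2$ and at $1$ of the spherical Eisenstein series of weight $m-2$. This is $\sum_{\mathfrak d|a^2}N\mathfrak d^{m-3}$. The normalising characters are $\epsilon(a)^{2m}$ on $G_2$ and $\epsilon(a)^m$ on $G_1$, and $\ell_y$ contributes $\alpha_y(a^2)$.

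3. The group $U(B')$ acts by $z\mapsto tzg^{-1}$, with $t\bar t=\mathrm{nr}(g)$. So $\phi'$ pulls back to it, and the stabiliser of $1$ is $T$. Define
\[
\Psi\Big(t\mat1101\mat a0u1\Big)=\chi(t)^{-1}\ba'(a)^{-1}\nu(t\bar ta)
\]
for $t\in\cO_{K,p}^\times$, $a\in\cO_p^\times$ and $u\in\cO_p$, and put $\Psi=0$ elsewhere. Here $\ba'$ is the character of $\phi'$.

Let $\Phi_1$ be the function on $B'_f$ which equals $\Psi$ at $p$, is the characteristic function of a small neighbourhood of $1$ at $S$, and is standard elsewhere. Let $\theta(h)$ be the theta series of $\Phi_1(h^{-1}z)$, multiplied by $\chi\circ\det$ on $G_1$. Since $\phi'$ is ordinary, the limit
\[
\theta'=\lim_n\Big(\frac{p^d}{\ba'(p)}\Big)^n\int\chi(\det h)^{-1}\,\theta(h)\,\phi'\big(h\mat{p^n}001\big)\,dh
\]
is an integral against a bounded measure. The integrals are over $U(B')(F)\backslash U(B')(\A_f)$, and the integrand is invariant under the lower triangular integral matrices at $p$.

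Let $\chi$ and $\nu$ vary over characters of finite order. Then $\theta'$ has trivial central character and the eigenvalues of $\pi'$ at split places, so it lies in $\pi'$. It is supported on indices prime to $p$ and is homogeneous under $\cO_p^\times$. Thus it is a twist of the form with a tame Whittaker function $W'$ in a fixed finite-dimensional space $\mathcal U$. By density this description holds for all $\chi$ and $\nu$.

Unfold the first coefficient of $\theta'$ over $T\backslash U(B')$. At $S$ only a neighbourhood of $1$ contributes. At the other places prime to $p$, the integral vectors of norm one form a single orbit of the maximal compact subgroup. At $p$ the integrand is constant on the support of $\Psi$, and $\mat1101\mat{p^n}001=b_n$. The coefficient is therefore a non-zero multiple of $\Theta'(\chi^{-1})$. Hence $W'\neq0$ for $\chi\in\cB$.

By Lemma \ref{inj}, some $\ell_{i,y}(W',E_{i,\epsilon^s})$ is non-zero. The local induced representations of $G_1$ are irreducible at this large $s$. So $E_{i,\epsilon^s}$ is the Siegel-Weil series of a function $\Phi_2$ on $K_f^{m-2}$.

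At $S$, take $\Phi''=\Phi_1\otimes\Phi_2$ and take $\Phi'$ supported near the chosen basis of $B'$. By weak approximation only $h$ with $h_p$ integral are needed. By \eqref{FJ}, each $\theta(h)E_{i,\epsilon^s}$ is then, up to a non-zero factor and the twist, a $\beta_0$-coefficient of $\mathcal E_{h_p\Psi}$. Here $g$ is a Levi element which carries the basis to a basis of the translated lattice. If all the resulting $c_\cK(\beta_0,g)$ vanished at $\chi$, integration would give $\ell_{i,y}(W',E_{i,\epsilon^s})=0$.
\end{proof}

\subsection{Cusp forms}
Consider holomorphic cusp forms on $G_2$ with the tame level of $\cK$. We allow all $p$-power levels as above, and all vector weights whose coefficient system has regular highest weight. Let $\mathbb H$ be the $p$-adically completed algebra generated on these spaces by the $U_a$ and the spherical operators at split places outside $S$ and $p$.

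\begin{lemma}\label{lift}
If all degenerate coefficients of $\mathcal F\in\mathcal V_2$ vanish, then $h\mapsto h\mathcal F$ extends continuously to $\mathbb H$.
\end{lemma}
\begin{proof}
We use results of Lan \cite[Theorems 5.2.1.1, 6.2.1.1, 8.2.1.2 and \S6.3]{Lan}, valid for any ramification of $p$. The Igusa variety of level $p^n$ has a smooth partial toroidal compactification, whose boundary $D$ is a relative normal crossings divisor. Modulo $p$, its partial minimal compactification is affine, and is open and closed in the locus of a projective model where the Hasse invariant is invertible. The sheaf $\cO(-D)$ has no higher direct images on the minimal compactification.

Discard the components without zero-dimensional cusps. Every component of the special fibre of $D$ contains such a cusp, since the other boundary strata are Igusa covers of Hilbert modular varieties, whose components all reach the cusps \cite{DP}. By the $q$-expansion principle, an integral $\mathcal F$ modulo $p^N$ is a section of $\cO(-D)/p^N$ at some level $n\geq N$.

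At this level all automorphic bundles are trivial modulo $p^N$. So $\mathcal F$ is a coordinate of a cuspidal section of any weight we choose. By the vanishing theorem and ampleness, its product with a suitable large power of the Hasse invariant lifts to a classical cusp form, as in \cite[Lemma 6.1]{HLTT}. This form has the same Fourier coefficients modulo $p^N$.
\end{proof}

Let $\Pi$ be generated by one of these cusp forms, with unit $U_p$-eigenvalue. Its base change is an isobaric sum of conjugate self-dual cuspidal representations (\cite[Corollaire 5.3]{Lab}, and \cite{Sh} for $F=\Q$). So it has a pure semisimple Galois representation $\rho_\Pi$, compatible with $\Pi$ at all split places, including those above $p$ \cite{Cara}.

The unit eigenvalue forces the Newton and Hodge polygons at each $w|p$ to meet in the middle. Hence $\rho_\Pi|_{G_{K_w}}$ has a stable plane $D_w$ carrying the two highest Hodge-Tate weights at each embedding, where $\epsilon$ has weight $1$. Moreover
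\begin{equation}\label{plane}
\det D_w\cdot\det(\rho_\Pi/D_w)^{-1}\quad\text{is the character}\quad a\mapsto U_a\,\epsilon(a)^{-4}.
\end{equation}
For example, in scalar weight $m$ the Hodge-Tate weights are $\frac m2,\frac m2-1,2-\frac m2,1-\frac m2$, and $U_a=N(a)^{2m}$ near $1$.

The slopes separate the two halves of the cuspidal support of $\Pi_w$. So the $U_a$ act by scalars on its ordinary part, and the ordinary part of $\mathbb H$ is reduced. Its local factors are Noetherian, being topologically finitely generated over pseudo-deformation rings \cite{Ch}.

\subsection{Proof of Theorem \ref{defin}}
It remains to prove \eqref{main}, and we may assume $\Delta_s\neq0$. Let $\cL_s$ vanish to order $c>0$ along a prime divisor of $\cB$. Choose a point $\chi_1$ on it, outside the sets of Lemma \ref{dist}. Choose it, together with a line through it, so that $\cL_s$ and $\Delta_s$ have the same orders on the line as along the divisor.

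Restrict $\chi$ to the quotient $\mathcal A=L[X]/X^c$ of the local ring of this line. Choose $\cK$ as in Proposition \ref{coef}(3). Over $\mathcal A$ all its degenerate coefficients vanish, and $c_\cK(\beta_0,g)$ is a unit.

Let $e'=\lim U_p^{n!}$. By Proposition \ref{coef}(2), $c_{e'\cK}(\beta_0,g)$ is also a unit. By Lemma \ref{lift},
\[
h\longmapsto c_{he'\cK}(\beta_0,g)\big/c_{e'\cK}(\beta_0,g)
\]
is a continuous map $e'\mathbb H\to\mathcal A$. By Lemma \ref{hecke} and Proposition \ref{coef}(2) it is a ring homomorphism, with the eigenvalues of that lemma and $U_a\mapsto\alpha_y(a)^2\epsilon(a)^m$.

Let $R$ be the power series ring in $X$ over the completion of $e'\mathbb H[1/p]$ at the resulting maximal ideal. It is reduced and surjects onto $\mathcal A$, with kernel $J$, say. Let $\rho_{\mathfrak q}$ be the semisimple representation at a minimal prime $\mathfrak q$, and let $\mathcal R$ be the image of $R[G_K]$ in the product of the $\mathrm{End}(\rho_{\mathfrak q})$. The trace form is non-degenerate. So $\mathcal R$ is finite over $R$, and its Artinian modules are continuous Galois modules.

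By \cite[Theorem 1.4.4]{BC}, $\mathcal R$ is a generalised matrix algebra. Label its blocks $1$, $2$ and $V$, for $\epsilon^s$, $\epsilon^{1-s}$ and $V_y\otimes\chi$, and call its entries $\mathcal R_{ij}$. We have $\mathcal R_{ij}\mathcal R_{ji}\subset J$ for $i\neq j$. For $\{i,j,l\}=\{1,2,V\}$ and any quotient $\mathcal A'$ of $\mathcal A$, \cite[Theorem 1.5.5]{BC} gives an injection
\begin{equation}\label{ext}
\mathrm{Hom}_R(\mathcal R_{ij}/\mathcal R_{il}\mathcal R_{lj},\mathcal A')\hookrightarrow\mathrm{Ext}^1_{\mathcal R\otimes\mathcal A'}(\rho_j,\rho_i),
\end{equation}
where $\rho_i$ is the representation of the block $i$.

\emph{Local conditions.} The existence of a stable plane satisfying \eqref{plane} is a closed condition, and classical points are dense. So each $\rho_{\mathfrak q}$ has such a plane $D_w$. At the closed point the character \eqref{plane} is $(V_y^+/V_y^-)\epsilon^{2s-1}$.

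By Lemma \ref{dist}, and since $y$ is general, there is $\sigma\in G_{K_w}$ with four distinct residual eigenvalues, for which only the pair $\{V_y^+\chi_1,\epsilon^s\}$ gives this ratio. The spectral idempotent $\varepsilon\in R[\sigma]$ of that pair projects onto $D_w$ for every $\mathfrak q$. Thus $(1-\varepsilon)g\varepsilon=0$ in $\mathcal R$ for all $g\in G_{K_w}$.

It follows that extensions of $\rho_1$ by $\rho_2$ in \eqref{ext} split at every $w|p$. Likewise, extensions of $\rho_1$ by $\rho_V$ come locally from $H^1(K_w,V_y^+(-s)\otimes\chi)$. At $S$ the local cohomology vanishes in both cases.

\emph{The cyclotomic extension.} Everywhere locally trivial classes in $H^1(K,\Q_p(1-2s))$ are dual to a subspace of $H^2(G_{K,Sp},\Q_p(2s))$. This group vanishes by Soul\'e's theorem \cite{So}. By \eqref{ext} and Nakayama's lemma, $\mathcal R_{21}=\mathcal R_{2V}\mathcal R_{V1}$. Hence $\mathcal R_{V2}\mathcal R_{21}\subset J\mathcal R_{V1}$. So $\mathrm{Hom}_R(\mathcal R_{V1},\mathcal A)$ embeds in the Selmer group of $V_y(-s)\otimes\chi$ over $\mathcal A$.

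\emph{Faithfulness.} Suppose that $\mathcal R_{V1}$ vanishes at a minimal prime $\mathfrak q$. Then so does $\mathcal R_{21}$. Hence $\rho_{\mathfrak q}$ has a stable line, contained in $D_w$ for all $w|p$. Specialise at a suitable classical point of that component. We obtain a character in some $\rho_\Pi$ whose Hodge-Tate weights are all at least $1$. This is impossible, because by purity its weights at two conjugate embeddings add up to $1$.

Thus $\mathcal R_{V1}$ is faithful, and its Fitting ideal is zero. So $\mathcal R_{V1}\otimes\mathcal A$ has length at least $c$, and so has the Selmer group over $\mathcal A$. That group is a quotient of the kernel over $\mathcal A$ of a matrix of determinant $\Delta_s$. Therefore $\Delta_s$ vanishes to order at least $c$. This proves \eqref{main} and the theorem. \qed

\section{Bounding the Heegner class via level raising}\label{raise}

Let now $r=1$. Let $\varphi$ be adapted and non-zero at $x_0$, and form $C$ and $M$ over a small neighbourhood $\cZ\times\cB$ of $(x_0,\chi_0)$.

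The image of $\Theta$ in $H^1(K_w,\V^-\otimes\chi)$ vanishes at a Zariski dense set of weight two points, where $\Theta$ is a Kummer class. So it is torsion. By Lemma \ref{dist}, $\V^-\otimes\chi$ is not trivial along any divisor, so this module is torsion-free. Hence $\Theta\in H^1(C)=\ker M$ is a column vector.

Conjugation by $\tau$ and Nekov\'a\v r's duality \cite[\S6]{Ne1} identify $C$ with its dual shifted by $3$. They turn $\Theta$ into a row vector $\Theta^*$ with $\Theta^*M=0$. By Proposition \ref{nonvan} and the connectedness of $\cW$, neither vector vanishes identically on $\{x_0\}\times\cB$. Write $\adj(M)$ for the adjugate matrix.

\begin{theo}\label{indef}
After shrinking $\cZ$, we have $\adj(M)=g\cdot\Theta\,\Theta^*$ with $g\in\cO(\cZ\times\cB)$.
\end{theo}

\subsection{The level raising hypersurfaces}
\begin{lemma}\label{hyper}
After shrinking $\cZ$, there is a set of points $x\in\cZ$, Zariski dense in every polydisc around $x_0$, each of which admits an inert prime $\fl\notin S$, $\fl\nmid p$, such that:
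\begin{itemize}
\item[1.] for one choice of sign, $\det(\Fr_\fl\mp1\,|\,\V)$ vanishes at $x$ with non-zero differential;
\item[2.] $\mathrm{loc}_\fl\,\Theta(x,\cdot)\neq0$ on $\cB$.
\end{itemize}
\end{lemma}
\begin{proof}
Choose $\chi_1\in\cB$ with $\kappa=\Theta(x_0,\chi_1)\neq0$. Let $\xi\in H^1(F,\ad V)$ be the class of a non-zero tangent vector to $\cZ$ at $x_0$. It is non-zero, since the weight varies.

Apply Lemma \ref{gal} with $F'=K^{\rm ab}$. The set $\xi(\Omega)$ spans $\ad V$. So $\mathrm{tr}(\xi(\omega)\tau)$ and $\kappa((\omega\tau)^2)$ are non-zero homomorphisms on $\Omega$. Choose $\omega$ at which both are non-zero, and put $\gamma=\omega\tau$. Choose the sign so that $(\gamma\mp\epsilon(\gamma))\kappa(\gamma^2)\neq0$.

The function $\det(\gamma\mp1\,|\,\V)$ vanishes at $x_0$, with derivative $\mp\mathrm{tr}(\xi(\omega)\tau)\neq0$. Take Frobenius elements $\Fr_\fl$ tending to $\gamma$. By Hensel's lemma the equations $\det(\Fr_\fl\mp1)=0$ define smooth hypersurfaces in a small $\cZ$, passing arbitrarily close to $x_0$. None contains $x_0$, by purity. Their union is therefore Zariski dense in every polydisc around $x_0$.

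At a point $x$ on one of them, $(\Fr_\fl\mp N\fl)\,\Theta(x,\chi_1)(\Fr_\fl^2)\neq0$ by continuity. Since the kernel of $\Fr_\fl\mp N\fl$ is $(\Fr_\fl^2-1)V_x$, this gives 2.
\end{proof}

\begin{lemma}\label{tangent}
For $x$ near $x_0$, the nearly ordinary first order deformations of $V_x$ with determinant $\epsilon$, unramified outside $S$ and $p$, form a space of dimension $d$.
\end{lemma}
\begin{proof}
It suffices to show that those of constant weight are trivial. They form the $H^1$ of a Selmer complex for $\ad\V$, so by semicontinuity we may take $x=x_0$. Such a deformation is de Rham, being an extension of de Rham characters in which the subobject has the larger weights. The local components of $\pi$ are generic, so its class lies in $H^1_f(F,\ad V)$. This group vanishes for every non-CM Hilbert newform and every $p$ \cite[Theorem B]{NT}.
\end{proof}

\subsection{Proof of Theorem \ref{indef}}
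Choose indices with $P=\Theta_i\Theta_j^*$ non-zero on $\{x_0\}\times\cB$, and put $Q=\adj(M)_{ij}$. Since $M\Theta=0$ and $\Theta^*M=0$, we have
\begin{equation}\label{PQ}
P\cdot\adj(M)=Q\cdot\Theta\,\Theta^*.
\end{equation}
By Lemma \ref{div}, it suffices to prove that $P(x,\cdot)$ divides $Q(x,\cdot)$ for $(x,\fl)$ as in Lemma \ref{hyper}. Note that $V_x\otimes\chi$ restricts to $1\oplus\epsilon$ on $G_{K_\fl}$.

\emph{The definite family.} Let $H^\sharp$ be the module $H$ for the algebra obtained from $B$ by changing the invariant at $\fl$, with maximal level at $\fl$. Its finite sets are the supersingular points modulo $\fl$. This identification is compatible with Hecke operators and with CM points \cite[\S3]{CV}.

The Kummer map over the residue field of $K_\fl$ gives $H^\sharp\to H/(\Fr_\fl^2-1)$. Composing with $\varphi_x$, we obtain an adapted map $\varphi_x^\sharp$ to the line $V_x/(\Fr_\fl^2-1)$. Its element \eqref{theta} is $\mathrm{loc}_\fl\,\Theta(x,\cdot)\neq0$. So $x$ is a point of the Hecke algebra of $H^\sharp$.

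This point is smooth. Allowing ramification at $\fl$ adds at most $\dim H^0(F_\fl,\ad V_x(-1))=1$ dimension to the space of Lemma \ref{tangent}. Classical points of $H^\sharp$ are unramified twists of the Steinberg representation at $\fl$, so $\det(\Fr_\fl\mp1)=0$ near $x$. By Lemma \ref{hyper}(1) this is a non-trivial linear condition. The tangent space thus has dimension at most $d$, which is the dimension of the Hecke algebra.

Hence $x$ is good, and $H^\sharp$ is free at $x$, being maximal Cohen-Macaulay. So $\varphi_x^\sharp$ lifts to an adapted eigenform, with element $\Theta^\sharp$.

\emph{Its Selmer complex.} Over $K_\fl$, the new family is an extension of $1$ by $\epsilon$. Its class $\mathbf n$ is non-zero and vanishes at $x$. Its local cohomology is the sum of two copies of $[\cO\xrightarrow{\mathbf n}\cO]$, in degrees $0,1$ and $1,2$.

Take the first copy as the local condition at $\fl$. It is generically acyclic. At $x$ it consists of $H^0(K_\fl,V_x)$ and the ramified line $H^1(K_\fl,\epsilon)$. Theorem \ref{defin} shows that $(\mathrm{loc}_\fl\,\Theta(x,\cdot))^2$ divides the resulting determinant $\Delta^\sharp(x,\cdot)$.

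Over $\{x\}\times\cB$, this complex is obtained from $C$ by allowing the ramified line at $\fl$ and then killing the unramified line. So it is represented by a matrix $\mat Mvu*$, where $u\Theta=\mathrm{loc}_\fl\,\Theta$. By the compatibility of global and local duality, $\Theta^*v$ is a unit times $\mathrm{loc}_\fl\,\Theta$. As $\det M=0$, the determinant of this matrix is $-u\,\adj(M)\,v$. Then \eqref{PQ} gives
\[
P(x,\cdot)\,\Delta^\sharp(x,\cdot)=(\text{unit})\cdot Q(x,\cdot)\,(\mathrm{loc}_\fl\,\Theta(x,\cdot))^2 .
\]
Hence $P(x,\cdot)$ divides $Q(x,\cdot)$. \qed

\section{Proof of the main results}

\subsection{Exceptional zeros}
Let $r$ and $B$ be as in Theorem B. By the theorem of Tunnell and Saito, $\pi_B$ contains a non-zero adapted vector. Lift it to an adapted eigenform near $x_0$.

Call $\fp|p$ \emph{exceptional} if $V^-\otimes\chi_0$ is trivial at a place above $\fp$. By purity $\pi_\fp$ is then a quadratic twist of the Steinberg representation, and the same triviality holds at both places above $\fp$. At these places $V\otimes\chi_0$ is an extension of $1$ by $\epsilon$, whose Kummer class has non-zero valuation. At the other places above $p$, the local condition of $C$ at $(x_0,\chi_0)$ is that of Bloch and Kato.

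Let $x$ move from $x_0$ in the parallel weight direction. Since $\cO_p^\times\to\Gamma$ has finite kernel and cokernel, there is a unique analytic germ $\chi_x$ through $\chi_0$ such that $\ba_x\chi_x$ is constant on $\cO_p^\times$. Let $\cO$ be the local ring at $x_0$ of the curve $\mathcal Y=\{(x,\chi_x)\}$. For exceptional $\fp$ the character $\ba_x\chi_{x}$ of $F_\fp^\times$ is unramified. Put
\[
\mathrm{Ex}=\prod_{\fp\text{ exceptional}}\big(1-(\ba_x\chi_x)(\varpi_\fp)^{-1}\big)\in\cO .
\]
This is non-zero. Indeed, at a classical point with all weights greater than two, the smooth part of $\chi_x$ is unitary and that of $\ba_x$ is not.

\begin{lemma}\label{impan}
On $\mathcal Y$, and after restriction to $K^{\rm ab}$ if $r=1$, we have $\Theta=\mathrm{Ex}\cdot\Theta^{\rm imp}$. If $\cP_{\chi_0}=0$, then $\Theta^{\rm imp}(x_0)=0$.
\end{lemma}
\begin{proof}
Sum in \eqref{theta} over the units $u$ modulo $p^n$ at an exceptional prime. With all matrices taken at $\fp$,
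\[
\sum_u\chi_x(u)\,\phi\big(t\mat{up^n}u01\big)=\sum_u\phi\big(t\mat{p^n}u01\big)=\ba_{x,\fp}(p^n)\big(\phi(t)-\ba_x(\varpi_\fp)^{-1}\phi(t\varpi_\fp)\big).
\]
Summing over $t$ produces the factor $\mathrm{Ex}$. Up to a constant, $\Theta^{\rm imp}$ is given by \eqref{theta} with $b_n$ replaced by $1$ at the exceptional primes, and with $t$ taken modulo the units there. As in \eqref{spec}, its value at $x_0$ is a limit of multiples of values of $\cP_{\chi_0}$.
\end{proof}

\begin{lemma}\label{impalg}
There is a conjugate self-dual Selmer complex $C^{\rm imp}$ over $\cO$, generically equal to $C|_{\mathcal Y}$, whose fibre at $x_0$ has $H^1=H^1_f(K,V\otimes\chi_0)$. Its determinant is that of $C|_{\mathcal Y}$ divided by $\mathrm{Ex}^2$.
\end{lemma}
\begin{proof}
At one place $w$ above each exceptional $\fp$, the character $\V^-\otimes\chi_x$ is unramified. Its unramified cohomology is a complex $[\cO\to\cO]$ in degrees $0,1$. Up to a unit, the differential is the $\fp$-factor of $\mathrm{Ex}$. Enlarge the local condition at $w$ by this complex, and shrink the condition at $\bar w$ by the dual complex, which lies in degrees $1,2$. Each change divides the determinant by that factor.

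At $x_0$, the boundary map $H^0(K_w,1)\to H^1(K_w,\epsilon)$ is injective and $H^1_{\rm ur}(K_w,1)\to H^2(K_w,\epsilon)$ is bijective, because the Kummer class has non-zero valuation. So the new condition at $w$ is concentrated in degree one, where it equals $H^1_f$. By duality the same holds at $\bar w$.
\end{proof}

\subsection{Proof of Theorem B}
Let $r=0$. By hypothesis $C^{\rm imp}$ is acyclic, so $\Delta|_{\mathcal Y}$ is a unit times $\mathrm{Ex}^2$. By Proposition \ref{nonvan} and Theorem \ref{defin}, it is divisible by $\Theta^2=\mathrm{Ex}^2(\Theta^{\rm imp})^2$. Hence $\Theta^{\rm imp}(x_0)\neq0$.

Let $r=1$. Since $\det M=0$, the generic rank of $H^1(C^{\rm imp})$ is at least one. By hypothesis, $C^{\rm imp}$ is then isomorphic to $[\cO\xrightarrow{0}\cO]$. A generator $z$ of its $H^1$ specialises to a non-zero class in $H^1(K,V\otimes\chi_0)$.

Write $\Theta|_{\mathcal Y}=az$ with $a\in\mathrm{Frac}(\cO)$. By Lemma \ref{impalg}, $\adj(M)|_{\mathcal Y}$ is a unit times $\mathrm{Ex}^2\,zz^*$. Theorem \ref{indef} shows that $a\neq0$ and $\mathrm{Ex}/a\in\cO$.

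Since $V$ has no $G_{K^{\rm ab}}$-invariants, restriction to $K^{\rm ab}$ is injective at $x_0$, and the cohomology over $K^{\rm ab}$ is torsion-free along $\mathcal Y$. There Lemma \ref{impan} gives $z=(\mathrm{Ex}/a)\,\Theta^{\rm imp}$. Hence again $\Theta^{\rm imp}(x_0)\neq0$.

In both cases $\cP_{\chi_0}\neq0$ by Lemma \ref{impan}. Statement 1 follows from Waldspurger's formula \cite{Wa1}. In statement 2 a Heegner point has infinite order, so the central derivative is non-zero by \cite[Theorem 1.2]{YZZ}. \qed

\subsection{An auxiliary CM field}
\begin{lemma}\label{aux}
Under the assumptions of Theorem A, suppose that $\dim H^1_f(F,V)=r\leq1$. Then there is a CM extension $K/F$, split above $p$, such that $\pi_K$ has root number $-1$ and $\ord_{s=1/2}L(s,\pi\otimes\eta)=1-r$.
\end{lemma}
\begin{proof}
As $\pi$ occurs on a Shimura curve and has no CM, the parity theorem \cite{Ne3} shows that its root number is $(-1)^r$.

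The root number of $\pi_K$ is $(-1)^d$ times a product of local signs at the finite places. These equal $+1$ where $K$ splits or $\pi$ is unramified. If $d$ is odd, require $K$ to split above $p$ and at all places where $\pi$ ramifies. If $d$ is even, make an exception at the given place $v\nmid p$. There, prescribe a quadratic extension with local sign $-1$, which exists because $\pi_v$ is square-integrable \cite{Wa2}.

For all such $K$ the twist $\pi\otimes\eta$ has root number $(-1)^{1-r}$. By \cite[Theorem B]{FH}, infinitely many of these twists have order of vanishing exactly $1-r$.
\end{proof}

\subsection{Proof of Theorem A}
Suppose that $\dim H^1_f(F,V)=r$, and take $K$ as in Lemma \ref{aux}. The KGZ theorem for $\pi\otimes\eta$ gives $\dim H^1_f(F,V\otimes\eta)=1-r$, so $\dim H^1_f(K,V)=1$. Theorem B with $\chi=1$ shows that $L(s,\pi)L(s,\pi\otimes\eta)$ has a simple zero at $s=1/2$. Therefore
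\[
\ord_{s=1/2}L(s,\pi)=r .
\]
The opposite implication and the last assertion are the KGZ theorem. \qed

\end{document}
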